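\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\drop}{\mathrm{drop}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

\title{Fast Distributed $(\ln 4+\eps)$-Approximation for Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Steiner tree problem} we are given a weighted graph and a set of terminals, and we look for a cheapest tree that contains all the terminals.

Sequential algorithms have had approximation ratios below 2 since Zelikovsky's work of 1993, and Byrka et al.\ reached $\ln 4+\eps<1.39$. Fast distributed algorithms have remained at ratio 2.

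We close this gap. For every constant $\eps>0$, we give a randomized $(\ln 4+\eps)$-approximation in the CONGEST model that takes $\tO(D+\sqrt n)$ rounds, where $n$ is the number of vertices and $D$ is the diameter of the network. The number of rounds is optimal up to polylogarithmic factors. The same algorithm runs in near-linear work and polylogarithmic depth on a PRAM, and hence in near-linear sequential time.
\end{abstract}

\section{Introduction}

The Steiner tree problem is one of the basic problems of network design. Its input is a connected graph $G=(V,E)$ with edge costs $c$ and a set $R\subseteq V$ of terminals. Its output is a tree of minimum cost that contains $R$. A minimum spanning tree (MST) of the terminals in the shortest-path metric is a 2-approximation, and a long line of sequential work has lowered the ratio to $\ln 4+\eps$ \cite{Zel,RZ,BGRS,TZ}.

A Steiner tree is the cheapest backbone for multicast among a set of processors, so it is natural to ask the network to compute one itself. In the CONGEST model, ratio $2+\eps$ can be obtained in $\tO(D+\sqrt n)$ rounds \cite{CML}, while an exact solution requires $\widetilde\Omega(n^2)$ rounds \cite{BCD}. As far as we know, it has been open whether any constant ratio below 2 is possible in a sublinear number of rounds.

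The sequential methods do not transfer directly. They enumerate $n^{\Theta(k)}$ components on $k$ terminals each, use the distances between all pairs of terminals, and add one component at a time. We show that all three steps can be avoided with no loss in the ratio.

\subsection{Our Contributions}

\subsubsection*{A distributed approximation algorithm}

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a randomized algorithm in the CONGEST model that runs in $\tO(D+\sqrt n)$ rounds and, with high probability, computes a $(\ln 4+\eps)$-approximate Steiner tree.
\end{theorem}

The hidden constant grows very quickly with $1/\eps$, but the exponent of $\log n$ does not depend on $\eps$. The round complexity is nearly optimal: the case $R=V$ is MST, which needs $\widetilde\Omega(D+\sqrt n)$ rounds for any constant ratio \cite{DHK}.

\subsubsection*{Application}

The algorithm uses only approximate single-source shortest paths, spanning forests and sums on trees. This gives the following.

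\begin{theorem}\label{thm:pram}
For every constant $\eps>0$, a $(\ln 4+\eps)$-approximate Steiner tree can be computed with high probability on a PRAM, with $\tO(|E|)$ work and polylogarithmic depth.
\end{theorem}

\subsection{Technical overview of our algorithm}

Censor-Hillel and Dory \cite{CD} treat distributed tree augmentation as covering the edges of a tree by links. They replace the input by a virtual instance in which every link runs between an ancestor and a descendant. They then solve that instance exactly in two traversals. On the way up, each vertex passes on \emph{altered weights}, from which the cost already accounted for has been subtracted. On the way down, the choices are read off. We likewise treat the improvement of a Steiner tree as a covering problem. A subgraph ``covers'' the edges of a tree on the terminals that it makes redundant, and we reduce the choice of a subgraph to two traversals of a virtual forest.

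\subsubsection*{Covering a tree on the terminals}

We use the local search of Traub and Zenklusen \cite{TZ}. It represents the current solution by a weighted spanning tree $T$ on the terminals. It makes progress when it finds a subgraph $Y$ that makes redundant a part of $T$ of weight more than $\ln 4$ times the cost of $Y$. To finish in polylogarithmically many steps, we need the surplus of each step to be a $1/\mathrm{polylog}(n)$ fraction of the weight of $T$.

The weight that $Y$ makes redundant is not additive. We make it additive by a random marking, which designates some terminals as \emph{heads} and groups the others into disjoint \emph{targets}. Each target has a prize, which is earned by connecting it to any head.

\subsubsection*{Building the virtual forest}

It remains to choose the branching vertices of many components at once. We give each component a weight that decays exponentially with its length. The total weight of the components through each vertex can then be estimated by a few shortest-path computations. This yields a large fractional packing of short components, which is never written down.

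We cannot sample components from the packing independently, since a shortest-path computation makes correlated choices for different vertices. Instead, we sample only \emph{vertices}. The sample contains many disjoint short components and is only a constant factor larger than their number, although the algorithm does not know which vertices belong together.

We then thin the sample and attach every vertex to a nearest possible parent. If a vertex has few possible parents, it gets the right one with constant probability. If it has many, then a very sparse subset of them suffices, and connecting that subset directly to the heads is cheap. In both cases the two traversals find a large surplus.

\medskip
\textbf{Roadmap:} Section~\ref{sec:local} reduces the problem to an improvement step. Section~\ref{sec:targets} defines heads and targets. Section~\ref{sec:step} gives the improvement step and proves Theorem~\ref{thm:main}. Section~\ref{sec:app} proves Theorem~\ref{thm:pram}, and Section~\ref{sec:dis} lists open questions.

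\subsection{Related Work}

\subsubsection*{Sequential and parallel algorithms}

Mehlhorn \cite{Meh} obtained ratio 2 in near-linear time. Zelikovsky \cite{Zel} gave ratio $11/6$, Robins and Zelikovsky \cite{RZ} gave $1.55$, and Byrka, Grandoni, Rothvo{\ss} and Sanit\`a \cite{BGRS} gave $\ln4+\eps$. Traub and Zenklusen \cite{TZ} obtained the last ratio by local search. Pr\"omel and Steger \cite{PS} gave a randomized parallel $(5/3+\eps)$-approximation with polynomial work. Recent work estimates the \emph{cost} of a Steiner tree within a factor below 2 from $\tO(n^{3/2})$ queries to a distance matrix \cite{MRTV}, without producing a tree.

\subsubsection*{Related work in the distributed setting}

Table~\ref{tab} summarizes the earlier algorithms. Lenzen and Patt-Shamir \cite{LP} and Coupette, Montaseri and Lenzen \cite{CML} treat the more general Steiner forest problem.

\begin{table}[h]
\centering
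\begin{tabular}{|l|l|l|}
\hline
Reference & Approximation & Rounds\\ \hline
Prior work \cite{CF} & 2 & $O(n\log n)$\\
Prior work \cite{SK} & 2 & $O(S+\sqrt n\log^* n)$\\
Prior work \cite{CML} & $2+\eps$ & $\tO(D+\sqrt n)$\\
\textbf{This paper} & $\ln 4+\eps$ & $\tO(D+\sqrt n)$\\ \hline
Lower bound \cite{DHK} & any constant & $\widetilde\Omega(D+\sqrt n)$\\
Lower bound \cite{BCD} & exact & $\widetilde\Omega(n^2)$\\ \hline
\end{tabular}
\caption{Steiner tree in the CONGEST model. $S$ is the shortest-path diameter.}\label{tab}
\end{table}

\subsubsection*{Techniques that we borrow}

The witness trees, harmonic potential and local search of Section~\ref{sec:local} come from \cite{BGRS,GORZ,TZ}. We only put them in a form that is easy to distribute. The random marking is a form of color coding \cite{AYZ}, and the recursion over a component follows Dreyfus and Wagner \cite{DW}. Estimating a sum by a minimum of exponential variables is due to Cohen \cite{Coh}. Doubling a fractional packing while freezing saturated elements is standard, see e.g.\ \cite{LN}. Our contribution is the improvement step that combines these tools, Theorem~\ref{thm:step}.

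\subsection{Preliminaries}

\textbf{The model.} In the CONGEST model, the graph $G$ is the network. In each synchronous round, every vertex may send $O(\log n)$ bits to each neighbor. A vertex initially knows the costs of its edges and whether it is a terminal. At the end it knows which of its edges are in the solution. Costs are positive integers bounded by $\poly(n)$, and $|R|\ge2$. The notation $\tO$ hides polylogarithmic factors, and ``with high probability'' means with probability $1-1/\poly(n)$.

\medskip
\textbf{Notation.} We fix $\eps\le 1/100$ with $1/\eps$ an integer, and set $k=2^{1/\eps}$. Hidden constants may depend on $\eps$. We fix a rational $\alpha$ with $\ln4\le\alpha\le(1+\eps)\ln 4$. We multiply all costs by $n/\eps$, so that every cost is at least $n/\eps$. Let $\OPT$ be the optimal cost, and let $\dist$ be the shortest-path distance. We write $d=\alpha\cdot\dist$, and the \emph{length} of a path is $\alpha$ times its cost.

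\begin{theorem}[Borchers and Du \cite{BD}]\label{thm:bd}
There is a family of trees in the metric $(V,\dist)$, called components, of total cost at most $(1+\eps)\OPT$, with the following properties. Each component has at most $k$ terminals, and these are exactly its leaves. The terminal sets of the components form a connected hypergraph on $R$.
\end{theorem}

\textbf{Distributed primitives.} The following tasks are known to take $\tO(D+\sqrt n)$ rounds, by breaking a tree into $O(\sqrt n)$ fragments of diameter $O(\sqrt n)$ \cite{KP,Thu,GZ}. We call them \emph{tree operations}.
\begin{itemize}
\item Computing a minimum spanning forest of a subgraph.
\item Computing a sum or a minimum over each connected component of a subgraph.
\item Orienting a forest towards given roots, and computing at every vertex the sum over its subtree and the sum over its path to the root.
\end{itemize}
We also use the deterministic algorithm of Rozho\v{n} et al.\ \cite{RGHZL}. It computes a $(1+\eta)$-approximate shortest-path tree from a single source in $\tO(\eta^{-2}(D+\sqrt n))$ rounds.

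\begin{lemma}\label{lem:sp}
Let $U\subseteq V$ be nonempty, with integer offsets $0\le o(u)\le\poly(n)$, and let $\delta(v)=\min_{u\in U}(o(u)+\dist(u,v))$. In $\tO(\eta^{-2}(D+\sqrt n))$ rounds we can compute a spanning forest of $G$ with roots in $U$ such that, for every $v$, the offset of its root plus the cost of its path to the root is at most $(1+\eta)\delta(v)$.
\end{lemma}
\begin{proof}
Let $\eta\le 1$ and $Q=\lceil 8n/\eta\rceil$. Take two copies of $G$. In the first, multiply the costs by $Q$. In the second, use unit costs. Join the two copies of each $u\in U$ by an edge of cost $Q\,o(u)+1$. This network has diameter $O(D)$, and $G$ simulates it with constant overhead.

Compute a $(1+\eta/4)$-approximate shortest-path tree from a vertex of the second copy, and restrict it to the first copy. The first copy of $v$ is at distance at most $Q\delta(v)+n$ from the source. So the quantity in the lemma is at most $(1+\eta/4)\delta(v)+\eta/4$. Both this quantity and $\delta(v)$ are integers, and the claim follows.
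\end{proof}

\section{A $(\ln4+\eps)$-approximation from an Improvement Step}\label{sec:local}

\subsection{Layers and links}

We turn a subgraph $Y$ of $G$ into a \emph{layer} as follows. Take a spanning forest of $Y$ and discard its trees that have no terminal. Root each remaining tree at a terminal, and delete every subtree that has no terminal. Each non-terminal vertex now \emph{picks} the edge to one of its children, uniformly and independently.

Following the picked edges downwards from any vertex leads to a terminal, its \emph{owner}. The edges that are not picked are called \emph{links}. We regard a link $\{u,v\}$ as joining the owners of $u$ and $v$. Its \emph{support} consists of the link and the two vertical paths from $u$ and $v$ to their owners. The links of a layer form a forest on $R$, which connects exactly the pairs of terminals that $Y$ connects.

The algorithm maintains a list of layers, each with its own copies of its edges. It also maintains a set $T$ of \emph{live} links that forms a spanning tree on $R$. For an edge $e$ of a layer, let $\mu(e)\le n$ be the number of live links whose support contains $e$. With $H_j=1+\frac12+\dots+\frac1j$ and $H_0=0$, define
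\[
C=\sum_{e:\,\mu(e)>0}c(e),\qquad \Phi=\sum_e c(e)H_{\mu(e)},\qquad w(f)=\sum_{e\in\text{support of }f}\Big\lfloor \frac{c(e)}{\mu(e)}\Big\rfloor\quad (f\in T).
\]
The edges with $\mu(e)>0$ connect $R$, so they contain a Steiner tree of cost at most $C$. The weights $w(f)$ are positive integers bounded by $\poly(n)$. Since $c(e)/\mu(e)\ge1/\eps$, we have
\begin{equation}\label{eq:basic}
(1-\eps)C\le w(T)\le C\le\Phi\le(1+\ln n)C .
\end{equation}

\begin{lemma}\label{lem:ln4}
If all the links of a new layer built from $Y$ are live, then its expected contribution to $\Phi$ is at most $\ln4\cdot c(Y)$.
\end{lemma}
\begin{proof}
For a non-root vertex $v$ of the layer, let $X_v$ be the value of $\mu$ on its parent edge. We show by induction from the root that $\E z^{X_v}\ge z/(2-z)$ for $z\in[0,1]$. Let $p$ be the parent of $v$. If $p$ is a terminal, then $X_v=1$ and the bound holds.

Otherwise, let $p$ have $j$ children. With probability $1-1/j$ the edge of $v$ is a link, and $X_v=1$. With probability $1/j$ it is picked, and $X_v=X_p+j-1$. The pick of $p$ is independent of $X_p$, so
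\[
\E z^{X_v}\ \ge\ \frac{z}{j(2-z)}\Big((j-1)(2-z)+z^{j-1}\Big)\ \ge\ \frac z{2-z},
\]
where we used $z^{j-1}\ge1-(j-1)(1-z)$. Therefore
\[
\E H_{X_v}=\int_0^1\frac{1-\E z^{X_v}}{1-z}\,dz\le\int_0^1\frac{2\,dz}{2-z}=\ln4. \qedhere
\]
\end{proof}

\subsection{The algorithm}

For a subgraph $Y$, let $\drop(Y)$ be the maximum weight of a set $F\subseteq T$ such that $T\setminus F$ and $Y$ together connect $R$. Sections~\ref{sec:targets} and~\ref{sec:step} prove the following.

\begin{theorem}[The improvement step]\label{thm:step}
There is a randomized procedure that, given $T$ and $w$, returns a subgraph $Y$ with $\drop(Y)\ge\alpha\,c(Y)$. If $w(T)\ge(1+13\eps)\alpha\,\OPT$, then
\[
\E\big[\drop(Y)-\alpha\,c(Y)\big]=\Omega\big(w(T)/\log^4n\big).
\]
The procedure uses $O(\log^2n)$ tree operations and $O(\log^2 n)$ calls to Lemma~\ref{lem:sp} with $\eta=\Omega(1/\log n)$.
\end{theorem}

The algorithm builds its first layer from an MST of $G$, with all links live. It then repeats the following $J=\Theta(\log^6n)$ times.
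\begin{enumerate}
\itemsep0em
\item Compute the weights $w$, and obtain $Y$ from Theorem~\ref{thm:step}.
\item Build a new layer from $Y$.
\item Replace $T$ by an MST of the old live links, with weights $w$, and the new links, with weight 0.
\end{enumerate}
It outputs a Steiner tree contained in the solution of smallest cost $C$ that it has seen.

\subsection{Correctness Proof}

\begin{lemma}\label{lem:ratio}
With high probability, the output costs at most $(\ln4+23\eps)\OPT$.
\end{lemma}
\begin{proof}
Step 3 keeps all the new links and removes a set $F$ of old links with $w(F)=\drop(Y)$. If an edge $e$ lies in the supports of $j$ links of $F$, then $H_{\mu(e)}$ decreases by at least $j/\mu(e)$. So the contribution of the old layers to $\Phi$ decreases by at least $w(F)$. By Lemma~\ref{lem:ln4}, the iteration decreases $\Phi$ in expectation by at least $\E[\drop(Y)-\alpha c(Y)]$.

Call a state \emph{bad} if $C>(1+15\eps)\alpha\,\OPT$. In a bad state, \eqref{eq:basic} gives $w(T)\ge(1+13\eps)\alpha\,\OPT$ and $w(T)=\Omega(\Phi/\log n)$. Thus an iteration that starts in a bad state multiplies $\Phi$, in expectation, by $1-\Omega(1/\log^5n)$.

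Let $\Psi_j$ be the potential after $j$ iterations if all the states so far are bad, and 0 otherwise. Then $\E\Psi_J\le(1-\Omega(1/\log^5n))^J\cdot\poly(n)$. Since $\Phi\ge1$, Markov's inequality shows that with high probability some state is not bad. Finally, $(1+15\eps)\alpha\le\ln4+23\eps$.
\end{proof}

\section{From Covering $T$ to Collecting Prizes}\label{sec:targets}

Throughout this section and the next, $T$ and $w$ are fixed. A \emph{$\theta$-cluster} is a connected component of $R$ under the links of $T$ of weight less than $\theta$. We write $T_{\le\theta}$ for the set of links of weight at most $\theta$.

\subsection{Patterns}

A \emph{pattern} consists of three things.
\begin{itemize}
\item A scale $\sigma\ge1$, which is a power of 2 and is at most the largest weight in $T$.
\item A rooted tree with at most $2k$ \emph{nodes}. Its root is $0$, its leaves are $1,\dots,q$ with $1\le q<k$, and its other nodes are called \emph{inner}. The inner nodes are numbered from $q+1$ onwards, so that each comes after its inner children. The parent of node $i$ is $p(i)$.
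\item Prizes $2\sigma>\tau_1\ge\dots\ge\tau_q>0$, which are multiples of $\eps\sigma/k$. We write $\tau=\sum_j\tau_j$.
\end{itemize}
There are $O(\log n)$ patterns. A \emph{placement} of a pattern is a map $\varphi$ from its nodes to $V$ that sends the root and the leaves to terminals. It need not be injective. Its length is
\[
\len(\varphi)=\sum_{i\ne0}d\big(\varphi(i),\varphi(p(i))\big).
\]

\begin{lemma}\label{lem:planted}
If $w(T)\ge(1+13\eps)\alpha\,\OPT$, then some pattern has $M_0$ placements, where $M_0\tau=\Omega(w(T)/\log n)$, with the following properties.
\begin{enumerate}[(a)]
\itemsep0em
\item Each placement has length at most $(1-7\eps)\tau$.
\item For each placement $\varphi$ and leaf $j$, the $\tau_j$-cluster of $\varphi(j)$ contains none of $\varphi(0),\dots,\varphi(j-1)$.
\item For each leaf $j$, different placements put $j$ in different $\tau_j$-clusters.
\end{enumerate}
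\end{lemma}
\begin{proof}
Order the components of Theorem~\ref{thm:bd} so that each one after the first shares a terminal with an earlier one. Root each component at such a terminal, and root the first at any of its terminals, $r$. The \emph{new} terminals of a component are those that differ from $r$ and appear in no earlier component. Order $R$ by listing $r$ and then the new terminals of the components, one component after another.

For $t\ne r$, let $b(t)$ be the minimum, over earlier terminals $t'$, of the largest weight on the path of $T$ from $t$ to $t'$. Then $b(t)>\theta$ exactly when $t$ is the first terminal of its component of $T_{\le\theta}$. Integrating over $\theta$ gives $\sum_{t\ne r}b(t)=w(T)$. Moreover,
\begin{equation}\label{eq:first}
\text{if }b(t)\ge\theta,\text{ then }t\text{ is the first terminal of its }\theta\text{-cluster.}
\end{equation}

For a component $K$, let $b(K)$ be the sum of $b(t)$ over its new terminals. Call $K$ \emph{good} if $b(K)\ge(1+10\eps)\alpha\,c(K)$. The other components have total $b$-value at most $(1+10\eps)(1+\eps)\alpha\,\OPT\le(1-\eps)w(T)$. So the good components have total $b$-value at least $\eps\,w(T)$.

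For a good $K$, let $\sigma$ be the largest power of 2 that is at most the largest $b(t)$ among its new terminals. Round each of these $b(t)$ down to a multiple of $\eps\sigma/k$. Keep only the paths from the root of $K$ to the new terminals whose rounded value is positive, and shortcut the inner vertices of degree 2. This gives a placement of a pattern whose prizes are the rounded values, and
\[
(1-\eps)b(K)\le b(K)-\eps\sigma\le\tau\le b(K).
\]
Its length is at most $b(K)/(1+10\eps)\le(1-7\eps)\tau$, which is (a). Take the pattern that receives the largest total $b$-value. Properties (b) and (c) follow from \eqref{eq:first} with $\theta=\tau_j$. Indeed, $\varphi(0)$ is earlier than $\varphi(j)$, and all the other terminals involved are distinct and have $b\ge\tau_j$.
\end{proof}

\subsection{Heads and targets}

Fix a pattern. For each leaf $j$, every $\tau_j$-cluster is \emph{$j$-marked} with probability $1/2$, and all these choices are independent. The \emph{type} of a terminal is the largest $j$ such that its $\tau_j$-cluster is $j$-marked, or 0 if there is no such $j$.

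A terminal of type 0 is a \emph{head}. For $j\ge1$, a \emph{target of type $j$} is the set of all the terminals of type $j$ in one $\tau_j$-cluster, if this set is nonempty. Its \emph{prize} is $\tau_j$. Different targets are disjoint. A placement is \emph{legal} if $\varphi(j)$ has type $j$ for $j=0,\dots,q$. It then \emph{uses} the targets that contain $\varphi(1),\dots,\varphi(q)$.

\begin{lemma}\label{lem:legal}
Each placement of Lemma~\ref{lem:planted} is legal with probability at least $2^{-k^2}$. No two of the legal ones use the same target.
\end{lemma}
\begin{proof}
It suffices that, for each leaf $j$, the $\tau_j$-cluster of $\varphi(j)$ is $j$-marked and the $\tau_j$-clusters of $\varphi(0),\dots,\varphi(j-1)$ are not. By (b), this has probability at least $2^{-k}$, independently for each $j$. The second claim is (c).
\end{proof}

\subsection{The correspondence between prizes and $T$}

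\begin{lemma}\label{lem:additive}
Let $\mathcal Z$ be a set of targets. If $Y$ connects some terminal of each target in $\mathcal Z$ to a head, then $\drop(Y)$ is at least the total prize of $\mathcal Z$.
\end{lemma}
\begin{proof}
By Kruskal's algorithm, $\drop(Y)=\int_0^\infty\Delta(\theta)\,d\theta$. Here $\Delta(\theta)$ is the decrease in the number of components of $(R,T_{\le\theta})$ when we add the connections made by $Y$. It suffices to show that $\Delta(\theta)$ is at least the number of targets in $\mathcal Z$ whose prize exceeds $\theta$.

Let $\tau_1,\dots,\tau_h$ be the prizes that exceed $\theta$. A component $X$ of $T_{\le\theta}$ lies inside one $\tau_j$-cluster for every $j\le h$. Give $X$ as a label the largest $j\le h$ for which this cluster is $j$-marked, or 0 if there is none. If $X$ contains a terminal of type $j$ with $0\le j\le h$, then its label is $j$. Hence $X$ meets at most one target whose prize exceeds $\theta$, and if it meets one, it contains no head. So the terminals that $Y$ connects in these targets lie in different components without heads. Each of these components is joined by $Y$ to a component with a head.
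\end{proof}

\section{An Improvement Step in $\tO(D+\sqrt n)$ rounds}\label{sec:step}

The procedure of Theorem~\ref{thm:step} chooses a uniformly random pattern and marks the clusters. If there is no head, or some type has no target, it returns the empty subgraph. Otherwise, it proceeds as follows.
\begin{enumerate}
\itemsep0em
\item It computes an implicit fractional packing of legal placements (Section~\ref{sec:pack}).
\item It samples vertices according to the packing (Section~\ref{sec:sample}).
\item It builds a virtual forest on the sample, and finds an optimal subforest (Section~\ref{sec:forest}).
\end{enumerate}
We call a placement \emph{short} if its length is at most $(1-6\eps)\tau$.

\subsection{Computing sums over the metric}

For a parameter $\beta$ with $1\le\beta\tau=O(\log n)$, define
\[
g(u,v)=e^{-\beta\min\{d(u,v),\,\tau\}},\qquad (\mathcal Gf)(v)=\sum_{u\in V}g(u,v)f(u).
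\]

\begin{lemma}\label{lem:kernel}
Suppose that each vertex $u$ holds a value $f(u)\ge0$. Using $O(\log n)$ calls to Lemma~\ref{lem:sp} with $\eta=\Omega(1/\log n)$, and $O(\log n)$ tree operations, all the vertices $v$ can estimate $(\mathcal Gf)(v)$ within a factor of 5, with high probability.
\end{lemma}
\begin{proof}
We may assume that $f\ne0$. Each $u$ with $f(u)>0$ draws an exponential variable $\xi_u$ of rate 1. The variable
\[
A(v)=\min_u\frac{\xi_u}{f(u)g(u,v)}
\]
is exponential with rate $F=(\mathcal Gf)(v)$. Let $a=\min_u\ln(\xi_u/f(u))$ and $o_u=\ln(\xi_u/f(u))-a\ge0$. Then
\[
\ln A(v)=a+\min\Big\{\beta\tau,\ \min_u\big(o_u+\beta d(u,v)\big)\Big\}.
\]
Vertices with $o_u>\beta\tau$ can be ignored. We scale the costs, round the offsets to within $1/100$, and apply Lemma~\ref{lem:sp} with $\eta=1/(100\beta\tau)$. This gives $\ln A(v)$ within an additive error of $1/10$.

Each of the events $A(v)<1/(4F)$ and $A(v)>2/F$ has probability less than $1/4$. By a Chernoff bound, the median of $O(\log n)$ independent repetitions lies in $[1/(5F),5/F]$ with high probability. We output its reciprocal.
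\end{proof}

Until Section~\ref{sec:finish} we assume that every such estimate is within its stated factor.

\subsection{A fractional packing}\label{sec:pack}

The packing is built in rounds $t=0,1,\dots$. In each round some targets are \emph{active}, and initially all are. Let $a_t=2^tn^{-2k}$. For a legal placement that uses only active targets, let
\[
x_t(\varphi)=a_t\prod_{i\ne0}g\big(\varphi(i),\varphi(p(i))\big),
\]
and let $x_t(\varphi)=0$ for all the other placements. The \emph{load} of a target is the total $x_t$-mass of the placements that use it.

\paragraph{Computing the loads.}
If some type has no active target, then $x_t=0$. Otherwise, we define functions on $V$ from the leaves of the pattern to its root.
\begin{itemize}
\itemsep0em
\item For a leaf $j$, let $I_j(u)=1$ if $u$ lies in an active target of type $j$, and $I_j(u)=0$ otherwise.
\item For $i\ne0$, let $Z_i=\mathcal GI_i$. This function is positive.
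\item For an inner node $i$, let $I_i(v)=\prod_{h:\,p(h)=i}Z_h(v)$.
\item Define $I_0(v)$ by the same product if $v$ is a head, and let $I_0(v)=0$ otherwise.
\end{itemize}
Let $\lambda_0=a_tI_0$ and $P_i(v,u)=g(v,u)I_i(u)/Z_i(v)$. Then $\sum_uP_i(v,u)=1$, and cancellation gives
\begin{equation}\label{eq:markov}
x_t(\varphi)=\lambda_0(\varphi(0))\prod_{i\ne0}P_i\big(\varphi(p(i)),\varphi(i)\big).
\end{equation}
For a function $f\ge0$, we write
\[
(fP_i)(u)=\sum_vf(v)P_i(v,u)=I_i(u)\cdot\mathcal G(f/Z_i)(u).
\]
By \eqref{eq:markov}, the mass of the placements with $\varphi(j)=u$ is obtained from $\lambda_0$ by applying the $P_i$ along the path from the root to $j$. Summing over a target gives its load.

All these quantities are obtained by a bounded number of products, quotients, nonnegative sums and applications of $\mathcal G$. So there is a constant $\Gamma\ge1$, depending only on $k$, such that we can estimate $\lambda_0$, every $fP_i$, and every load within a factor of $\Gamma$.

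\paragraph{The rounds.}
We set
\[
\beta=\frac{\ln(4k\Gamma^2n^{2k})}{\eps\tau},
\]
and let $t^*$ be the least integer with $a_{t^*}e^{-\beta(1-7\eps)\tau}\ge\Gamma$. Then $1\le t^*=O(\log n)$. At the end of each round, we deactivate every target whose estimated load is at least 1. The procedure chooses $t\in\{0,\dots,t^*\}$ uniformly and uses $x=x_t$. Let $m$ be the total mass of $x$. If $m=0$, the procedure returns the empty subgraph.

\begin{lemma}\label{lem:pack}
Suppose that there are $M_1\ge1$ legal placements of length at most $(1-7\eps)\tau$, no two of which use the same target. With probability at least $1/(t^*+1)$, the following all hold.
\begin{enumerate}[(i)]
\itemsep0em
\item Every load in $x$ is at most $2\Gamma$.
\item $m\ge M_1/(k\Gamma(t^*+1))$.
\item The short placements have mass at least $m/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In round 0 the total mass is at most 1. A target that stays active has load less than $\Gamma$, and a load at most doubles from one round to the next. So (i) holds in every round.

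Imagine running all the rounds $0,\dots,t^*$. If one of the $M_1$ placements still uses only active targets in round $t^*$, then its mass is at least $\Gamma$, and its targets are deactivated in that round. So each of the $M_1$ placements loses a target at some point. Hence there is a round that deactivates $\kappa\ge M_1/(t^*+1)$ targets, and $\kappa\ge1$. The procedure chooses this round with probability $1/(t^*+1)$. Each of these targets has load at least $1/\Gamma$, and all the loads sum to $qm$. Thus $m\ge\kappa/(k\Gamma)$, which gives (ii) and also $m\ge1/(k\Gamma)$.

A placement that is not short has mass at most $a_{t^*}e^{-\beta(1-6\eps)\tau}\le2\Gamma e^{-\beta\eps\tau}$. There are at most $n^{2k}$ placements, so these have total mass at most $1/(2k\Gamma)\le m/2$.
\end{proof}

\subsection{Sampling vertices}\label{sec:sample}

For the root and for each inner node $i$, we create $N_i(u)$ \emph{copies} of each vertex $u$. We go from the root of the pattern downwards. For an inner node $i$, let $\lambda_i=N_{p(i)}P_i$. Each vertex $u$ multiplies its estimate of $\lambda_i(u)$ by $\Gamma$, which gives a value $\hat\lambda_i(u)\in[\lambda_i(u),\Gamma^2\lambda_i(u)]$. It then draws $N_i(u)$ independently from the Poisson distribution with mean $\hat\lambda_i(u)$. The root is treated in the same way, using $\lambda_0$. Let $N$ be the total number of copies created for inner nodes.

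A \emph{planted family} is a set of short legal placements, where each placement $\varphi$ is assigned, for every inner node $i$, one of the $N_i(\varphi(i))$ copies of $\varphi(i)$. No two placements may use the same copy or the same target. Let $M$ be the largest size of a planted family.

\begin{lemma}\label{lem:sample}
There is a constant $\Lambda$, depending only on $k$, such that if $x$ satisfies (i) and (iii), then $\E\big[M\cdot\mathbf 1_{N\le\Lambda M}\big]=\Omega(m)$.
\end{lemma}
\begin{proof}
The expected number of root copies is at most $\Gamma^2m$. Going from a node to a child multiplies the expected number of copies by at most $\Gamma^2$. So $\E N\le2k\Gamma^{4k}m$.

A sum of independent Poisson variables is Poisson, so we may generate the copies in the following equivalent way. At each $v$ there are $\mathrm{Poisson}(\lambda_0(v))$ \emph{regular} root copies. Each copy of a vertex $v$ for node $p(i)$ independently produces $\mathrm{Poisson}(P_i(v,u))$ \emph{offspring} at each $u$, for the inner node $i$. Extra copies make up the difference between $\hat\lambda_i$ and $\lambda_i$. Thus each copy has $\mathrm{Poisson}(1)$ offspring for each inner child $i$, at independent positions with distribution $P_i(v,\cdot)$.

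From each regular root copy we try to grow a placement. For an inner child, we take a uniformly random offspring, and we fail if there is none. For a leaf $j$ whose parent is placed at $v$, we draw a terminal from $P_j(v,\cdot)$. The attempts are independent and use disjoint copies. Each succeeds with the same probability $\gamma_1\ge(1-1/e)^{2k}$, independently of the positions. By \eqref{eq:markov}, the resulting placements form a Poisson process with intensity $\gamma_1x$.

Retain each of them with probability $\gamma_2=1/(4k\Gamma)$. Given that a placement is retained, the expected number of other retained placements that share a target with it is at most $q\gamma_2\cdot2\Gamma\le1/2$, by (i). The retained short placements that share no target form a planted family. By (iii), $\E M\ge\gamma_1\gamma_2m/4$.

So there is a constant $\Lambda$ with $\E N\le\Lambda\,\E M/2$. Finally,
\[
\E\big[M\cdot\mathbf 1_{N\le\Lambda M}\big]\ge\E M-\E N/\Lambda\ge\E M/2. \qedhere
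\]
\end{proof}

\subsection{Finding an optimal subforest}\label{sec:forest}

In this subsection, all calls to Lemma~\ref{lem:sp} use zero offsets and $\eta=\eps/3$. We define constants $K_i\ge2$ and $\rho_i$ for the inner nodes $i$, in increasing order of $i$:
\[
\rho_i=\frac12\prod_{\text{inner }h<i}\frac{16^{-k}}{K_h},\qquad K_i=\Big\lceil\frac{12k^2\Lambda}{\eps\rho_i}\Big\rceil ,
\]
where we take $\Lambda\ge 1$. Let $\rho_0$ be given by the same formula as $\rho_i$, with the product over all the inner nodes.

\paragraph{Building the virtual forest.}
\begin{enumerate}
\item Compute approximate distances to the set of heads. Discard the copies of every vertex whose computed path to a head has length more than $2\tau$. All the copies within $d$-distance $\tau$ of a head remain.
\item For each inner node $i$, \emph{select} each remaining copy independently with probability $1/K_i$. Let $S_i$ be the set of vertices that have a selected copy. Let $S_0$ be the set of heads.
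\item Choose $i^*$ uniformly among the root and the inner nodes. Let $p'$ agree with $p$, except that $p'(i^*)=0$ if $i^*\ne0$.
\item The \emph{items} of node $i$ are the vertices of $S_i$ if $i$ is not a leaf, and the targets of type $i$ if $i$ is a leaf. Items of different nodes are regarded as different. For each $i\ne0$, apply Lemma~\ref{lem:sp} to $S_{p'(i)}$. This gives each vertex a path to an item of $p'(i)$, which we call its \emph{parent}. A target uses the shortest of the paths of its terminals, and the corresponding parent. If $S_{p'(i)}$ is empty, the items of $i$ have no parent.
\end{enumerate}
The items form a forest of depth at most $2k$, in which each edge stands for a path in $G$. Let $\ell(a)$ be the length of the path from item $a$ to its parent. Items that are not targets have prize 0.

Call a set of non-head items \emph{closed} if each of its members has a parent that is in the set or is a head. The \emph{profit} of a closed set is its total prize minus its total length.

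\paragraph{The two traversals.}
A closed set of maximum profit is found in two traversals, which resemble those of \cite{CD}. In the first traversal, from the leaves to the root, each item $a$ with a parent computes
\[
\val(a)=\mathrm{prize}(a)-\ell(a)+\sum_{b\text{ child of }a}\max\{0,\val(b)\}.
\]
In the second traversal, $a$ is \emph{kept} if $\val(a)>0$ and its parent is a head or is kept. By induction, $\val(a)$ is the best contribution of the subtree of $a$, given that $a$ is taken. So the kept items form a closed set of maximum profit $\Pi\ge0$. The procedure returns the union $Y$ of their paths.

Each kept target is connected by $Y$ to a head, and $\alpha\,c(Y)$ is at most the total length of the kept items. By Lemma~\ref{lem:additive},
\begin{equation}\label{eq:profit}
\drop(Y)-\alpha\,c(Y)\ge\Pi\ge0 .
\end{equation}
This holds whatever the outcomes of the earlier estimates.

\subsection{Correctness Proof}\label{sec:finish}

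\begin{lemma}\label{lem:forest}
If there is a planted family of size $M$, and $N\le\Lambda M$, then $\E\,\Pi=\Omega(M\tau)$.
\end{lemma}
\begin{proof}
Consider a planted placement $\varphi$. It is short, so its copies are not discarded. For $i\ne0$, let $r_i=d(\varphi(i),\varphi(p(i)))$. Let $X_i$ be $\{\varphi(i)\}$ if $i$ is inner, and the target that contains $\varphi(i)$ if $i$ is a leaf. If $p(i)$ is inner, the \emph{candidates} of $i$ are the remaining copies for node $p(i)$ within $d$-distance $(1+\eta)r_i$ of $X_i$. The planted copy for $p(i)$ is one of them.

\paragraph{Trimming.}
The \emph{branch} of a node $i\ne0$ consists of $i$ and its descendants. Its \emph{gain} is the sum of its prizes minus $(1+\eps)$ times the sum of its values $r_h$. The branches of the children of the root have total gain at least $\tau-(1+\eps)(1-6\eps)\tau\ge5\eps\tau$.

As long as some branch has gain less than $\eps\tau/k$, delete it and recompute the gains. There are at most $2k$ deletions, so the total gain stays at least $3\eps\tau$. Hence some branch remains. Every remaining branch has gain at least $\eps\tau/k$, and every remaining inner node has a child. From now on we use the trimmed tree of $\varphi$.

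\paragraph{Choosing a branch.}
Call an inner node $i$ \emph{crowded} if one of its children has more than $K_i$ candidates. If there is a crowded node, let $i$ be the one with the smallest number, and let $h$ be such a child. Otherwise, let $i=0$ and let $h$ be a child of the root. We call $i$ the \emph{index} of $\varphi$, and we let $B(\varphi)$ be the branch of $h$. No inner node of $B(\varphi)$ is crowded. If $i\ne0$, all the inner nodes of $B(\varphi)$ are smaller than $i$.

At least $M/(2k)$ planted placements have the same index $i$. We consider only these placements, and we condition on $i^*=i$, which has probability at least $1/(2k)$.

\paragraph{Successful placements.}
Call $\varphi$ \emph{successful} if both of the following hold.
\begin{enumerate}[(I)]
\item For each inner node $z$ of $B(\varphi)$, the planted copy for $z$ is selected, and no other candidate of a child of $z$ is selected.
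\item If $i\ne0$, some candidate of $h$ is selected.
\end{enumerate}
For one node $z$, condition (I) has probability at least $K_z^{-1}(1-1/K_z)^{2kK_z}\ge16^{-k}/K_z$. Condition (II) has probability at least $1-(1-1/K_i)^{K_i}\ge1/2$. Different nodes use independent selections, so $\varphi$ is successful with probability at least $\rho_i$.

Let $\varphi$ be successful. For each node $y$ of $B(\varphi)$, the set $X_y$ is an item of $y$. If $y\ne h$, then $S_{p(y)}$ contains a vertex within distance $r_y$ of $X_y$, so this item has $\ell\le(1+\eta)r_y$. Its parent therefore carries a selected candidate of $y$. By (I), its parent is $\varphi(p(y))$. The item $X_h$ has a parent in $S_i$, with $\ell\le(1+\eta)^2r_h\le(1+\eps)r_h$. Thus the items of $B(\varphi)$ form a tree of the virtual forest that hangs from $S_i$, and their prizes exceed their lengths by at least $\eps\tau/k$.

Two successful placements share no item. They use different targets. If they had the same vertex at an inner node $z$ of both branches, then two different copies of this vertex would be selected, which contradicts (I).

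\paragraph{A profitable closed set.}
Take the items of the branches of all the successful placements. If $i=0$, this set is closed, and its expected profit is at least $\frac{\eps\tau}{k}\cdot\frac{\rho_0M}{2k}$.

If $i\ne0$, add the items of $S_i$. Since $p'(i)=0$, the set is now closed. Each added item is within $d$-distance $2\tau$ of a head, so it has $\ell\le3\tau$. Also, $\E|S_i|\le\Lambda M/K_i$. By the choice of $K_i$, the expected profit is at least
\[
\frac{\eps\tau}{k}\cdot\frac{\rho_iM}{2k}-\frac{3\tau\Lambda M}{K_i}\ \ge\ \frac{\eps\rho_i}{4k^2}\,M\tau .
\]
In both cases $\Pi$ is at least the profit of this set. For the other values of $i^*$ we use $\Pi\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
The first claim is \eqref{eq:profit}. Suppose that $w(T)\ge(1+13\eps)\alpha\,\OPT$. The procedure chooses the pattern of Lemma~\ref{lem:planted} with probability $\Omega(1/\log n)$. In that case, by Lemma~\ref{lem:legal}, the number $M_1$ of its placements that are legal has expectation $\Omega(M_0)$.

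By Lemma~\ref{lem:pack}, with probability $\Omega(1/\log n)$ the packing satisfies (i) and (iii) and has $m=\Omega(M_1/\log n)$. Given such a packing, Lemmas~\ref{lem:sample} and~\ref{lem:forest} give $\E\,\Pi=\Omega(m\tau)$. Since $\Pi\ge0$ always,
\[
\E\,\Pi=\Omega\big(M_0\tau/\log^3n\big)=\Omega\big(w(T)/\log^4n\big).
\]

We assumed that all the estimates of Lemma~\ref{lem:kernel} are within their factor. Formally, we analyzed an ideal procedure that replaces any other estimate by the exact value. The real procedure differs from it with probability at most $n^{-c}$, for a constant $c$ of our choice. Since $0\le\Pi\le w(T)$, the two expectations differ by at most $n^{-c}w(T)$, which does not affect the bound.

There are $O(\log n)$ packing rounds. Each round, and the sampling, uses $O(1)$ applications of Lemma~\ref{lem:kernel} and $O(1)$ sums over clusters. Section~\ref{sec:forest} uses $O(1)$ shortest-path forests. In each of them, path lengths are sums along paths to the root, and the two traversals are sums and broadcasts within its trees. An edge belongs to $Y$ if the subtree below it contains the starting point of a kept path, which is a subtree sum. This gives the stated number of operations.
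\end{proof}

\subsection{Time analysis}

The links of $T$ join terminals that need not be adjacent, so we simulate a virtual network $\widehat G$. It has one copy of $G$ for each of the $J+1$ layers. For each $v\in V$, it also has a hub that is adjacent to all the copies of $v$. This network has $\tO(n)$ vertices and diameter $O(D)$, and $G$ simulates each of its rounds in $O(J)$ rounds.

Take the picked edges of all the layers, together with the hub edges of the terminals. The component of a terminal in this subgraph consists of the vertices that it owns and its own copies, and each link is an edge between two such components. So step 3 of the algorithm, the $\theta$-clusters, the marks and the sums over targets are all tree operations on $\widehat G$.

Within a layer, root the paths of picked edges at their owners. For a picked edge $e$, the value $\mu(e)$ is the number of endpoints of live links in the subtree of $e$. The weight $w(f)$ is then $c(f)$ plus two sums along paths to a root. Building a layer, and extracting the final tree, also take $O(1)$ tree operations. Global random choices are broadcast in $O(D)$ rounds.

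The real numbers in Sections~\ref{sec:pack} and~\ref{sec:sample} are needed only up to constant factors, so we store them in floating point with $O(\log n)$ bits. The exponential and Poisson variables are sampled up to an error of $1/\poly(n)$. By (i) we have $m=O(n)$, so by Markov's inequality all the counts $N_i(u)$ are $\poly(n)$ with high probability. If they are not, the procedure returns the empty subgraph. These failure probabilities are absorbed as in the proof of Theorem~\ref{thm:step}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm has $J=O(\log^6n)$ iterations. Each performs $O(\log^2n)$ tree operations on $G$ or $\widehat G$, and $O(\log^2n)$ shortest-path computations with $\eta=\Omega(1/\log n)$. Each of these takes $\tO(D+\sqrt n)$ rounds. The ratio follows from Lemma~\ref{lem:ratio}, applied with $\eps/23$ or any smaller admissible value in place of $\eps$.
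\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:pram}]
Apart from local computations at vertices and edges, the algorithm makes polylogarithmically many calls to tree operations and to approximate shortest-path trees. All the calls are on graphs with $\tO(|E|)$ edges. On a PRAM, the tree operations take near-linear work and polylogarithmic depth, by Bor\r{u}vka's algorithm and Euler tours \cite{Jaja}. A $(1+\eta)$-approximate shortest-path tree takes $\tO(\eta^{-2}|E|)$ work and polylogarithmic depth \cite{RGHZL}. The analysis of the ratio is unchanged.
\end{proof}

Running the parallel algorithm on one processor gives a sequential $(\ln4+\eps)$-approximation in $\tO(|E|)$ time.

\section{Discussion}\label{sec:dis}

We have shown that the ratio $\ln4+\eps$ for Steiner tree can be reached in nearly optimal distributed time. Three questions remain.

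First, our algorithm uses randomness for the marks, the estimates and the sampling. Is there a deterministic algorithm with ratio below 2 that takes $\tO(D+\sqrt n)$ rounds?

Second, the constants $K_i$ grow very quickly with $k=2^{1/\eps}$, so the algorithm is not practical. Is there a simple algorithm with a moderate constant and a ratio below 2?

Finally, Section~\ref{sec:step} packs small trees into a shortest-path metric without computing that metric. Other problems whose approximation algorithms use bounded-size components, such as Steiner versions of connectivity augmentation, may admit the same treatment.

\end{document}
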